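\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\noindent
{\Large\bf Least action flows with unbounded velocity and pressure}\\[5mm]

\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.}
We consider Brenier's least action problem for an ideal incompressible fluid.
We prove that in every sufficiently large dimension, neither the pressure nor the velocity of a minimizing flow has to be locally bounded.
The flow we construct is the only minimizer for its endpoints, and it blows up at a single point, interior both in space and in time.
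It consists of a potential flow and a dilute population of particles, which are accelerated over infinitely many scales by the pressure they generate.

\section{Introduction}

Let $D$ be a flat torus or a bounded domain of dimension $d$, filled with an ideal incompressible fluid.
According to Arnold \cite{Ar66}, the motions of the fluid are the geodesics of the group of volume preserving diffeomorphisms of $D$.
In \cite{Br89}, Brenier relaxed the corresponding two-point problem: one minimizes the kinetic action among the measures on paths which have Lebesgue marginals and a given joint law of the initial and final positions.
He later showed in \cite{Br93} that the minimizers share a pressure $p$, unique up to a function of time, and in \cite{Br99} that $\nabla p$ is a locally finite measure.
On the torus, Ambrosio and Figalli \cite{AmFi08} improved this to
\begin{equation}\label{af}
p\in L^2_{\rm loc}\big((-T,T);BV(D)\big).
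\end{equation}

Estimate (\ref{af}) leaves open whether $p$ is locally bounded, and no interior bound is available for the velocities either.
The question matters for the description of the minimizers: in \cite{AmFi09}, almost every trajectory is shown to minimize $\int(\frac12|\dot\omega|^2-p)\,dt$, but only among the curves along which a maximal function of $p$ is integrable, a restriction which is void for bounded $p$.
For the related mean field games with a density constraint, boundedness of the pressure was obtained by Lavenant and Santambrogio \cite{LaSa19}.
For fluids, Brenier \cite{Br13} gave an example whose pressure is not $C^2$, and conjectured that $p$ is always semiconcave in space, which is much more than boundedness.
Further explicit minimizers may be found in \cite{BeFiSa09}.
To the best of our knowledge, no minimizer with unbounded interior velocity or pressure has been known.

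The purpose of this paper is to construct one.
The construction needs $d$ to be large.
It answers the general question in the negative, but it does not decide the cases $d=2,3$.

In Section 2 we state the main result, Theorem \ref{main}, and reduce it to a property of individual trajectories.

In Section 3 we study the force generated by a homogeneous cloud of free particles.
Proposition \ref{model} provides a cloud with two features: its force slows down the fast outgoing particles, and the integral of $-p$ along a line has a convexity property with respect to translations of the line.

In Section 4 we let the density and the speed of the cloud vary logarithmically with the scale, and we turn it into an exact solution of the equations of motion; see Proposition \ref{fixed}.
A derivative is lost in these equations and recovered by averaging in the velocity, a mechanism which was used by Han-Kwan and Rousset \cite{HaRo16} in Sobolev spaces.

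In the last section we show that all the trajectories of this solution are global minimizers, and we conclude with two remarks.

\section{Minimizing flows and their pressure}

Let $D$ be a flat torus or the closure of a bounded domain of $\R^d$, with $0$ as an interior point.
For a finite measure $\eta$ on $C([-T,T];D)$ we set
$$
\mathcal A(\eta):=\int\!\!\int_{-T}^T\tfrac12|\dot\omega(t)|^2\,dt\,\eta(d\omega),
$$
and we call the image of $\eta$ under $\omega\mapsto(\omega(-T),\omega(T))$ its {\it endpoint law}.

\begin{defi}
The measure $\eta$ is an {\rm incompressible flow} if all its time marginals are the Lebesgue measure.
It is {\rm minimizing} if $\mathcal A(\eta)$ is finite and minimal among the incompressible flows with the same endpoint law.
A distribution $p$ is a {\rm pressure} for $\eta$ if
\begin{equation}\label{mult}
\langle p,\rho'-1\rangle\le\mathcal A(\eta')-\mathcal A(\eta)
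\end{equation}
for every $\eta'$ with the same endpoint law and with marginals $\rho'(t,x)dx$, where $\rho'-1$ is a test function bounded by $\frac12$.
\end{defi}

The pressure is unique up to a distribution depending only on time; see \cite{Br93} and \cite{AmFi09}.

\begin{thm}\label{main}
There exists $d_0$ such that for all $d\ge d_0$ and $T>0$ one can find $\gamma>0$ and an incompressible flow $\eta$ in $D$ for which the following assertions hold.

\vspace{0.2cm}
i) $\eta$ is the only minimizing flow with its endpoint law.

\vspace{0.2cm}
ii) The $\eta$-essential supremum of $|\dot\omega(t)|$ is finite for $t\ne0$, and it is comparable to $(\log\frac1{|t|})^{\gamma}$ as $t\to0$.

\vspace{0.2cm}
iii) $\eta$ has a pressure $p$ which is continuous, and $C^4$ in $x$, outside the point $(0,0)$, and $-p(0,x)$ is comparable to $(\log\frac1{|x|})^{2\gamma}$ as $x\to0$.
\end{thm}

By iii), the oscillation of $p(t,\cdot)$ on any ball centered at $0$ tends to infinity as $t\to0$. Hence:

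\begin{coro}
No pressure of $\eta$ is essentially bounded near $(0,0)$.
\end{coro}

We shall use the following form of the sufficient condition for optimality from \cite{Br89} and \cite{AmFi09}.
We write $S_p(\omega):=\int_{-T}^T(\frac12|\dot\omega|^2-p(t,\omega))\,dt$.

\begin{lem}\label{crit}
Let $\eta$ be an incompressible flow of finite action, and let $p$ be a Borel function with $\int\sup_x|p(t,x)|\,dt<\infty$.
Assume that $\eta$-a.e. path is the only minimizer of $S_p$ with its endpoints.
Then $\eta$ is the only minimizing flow with its endpoint law, and $p$ is a pressure for $\eta$.
\end{lem}

\begin{proof}
If $\eta'$ has the same endpoint law, couple it with $\eta$ so that the endpoints coincide.
Then $\int S_p\,d\eta'\ge\int S_p\,d\eta$, with equality only if $\eta'=\eta$.
This inequality is (\ref{mult}), whose left side vanishes when $\eta'$ is incompressible.
\end{proof}

\section{A homogeneous model}

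We write $\hat x:=x/|x|$.
A {\it profile} is a smooth compactly supported function $F(e,v)\ge0$ on $\mathbb S^{d-1}\times\R^d$ which depends only on $|v|$ and $|e\cdot v|$.
For $0\le\alpha\le\frac18$ set
$$
\Pi^\alpha(t,x):=\int v\otimes v\;|y|^\alpha F(\hat y,v)\,dv\quad(y=x-tv),
\qquad E^\alpha:=\dv\Pi^\alpha .
$$
The field $E^\alpha$ is smooth in $(\alpha,t,x)$ for $(t,x)\ne(0,0)$; when $t\ne0$, take $y$ as the variable of integration.
It is radial in $x$, even in $t$, and homogeneous of degree $\alpha-1$ in $(t,x)$.
Writing $E^\alpha=-\nabla p^\alpha$, we define
$$
H^\alpha_v(b):=-\int_0^\infty\big[p^\alpha(t,tv+b)+p^\alpha(t,tv-b)-2p^\alpha(t,tv)\big]dt .
$$
This function is homogeneous of degree $1+\alpha$ in $b$, and for $b\neq0$
\begin{equation}\label{gradH}
\begin{aligned}
\nabla H^\alpha_v(b)&=\int_0^\infty\big[E^\alpha(t,tv+b)-E^\alpha(t,tv-b)\big]dt,\\
D^2H^\alpha_v(b)&=\int_\R DE^\alpha(t,tv+b)\,dt .
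\end{aligned}
\end{equation}
In particular, it is smooth in $(\alpha,v,b)$ for $b\ne0$.

\begin{prop}\label{model}
If $d$ is large, there exist $a,c,\kappa\in(0,1)$ and a profile $F$ supported in $\{a<|v|<2\}$ such that:

\vspace{0.2cm}
i) $x\cdot E^0(0,x)$ is a negative constant.

\vspace{0.2cm}
ii) $v\cdot E^0(1,v)+\kappa|v|^2$ is positive for $|v|=a$ and negative for $|v|=2$.

\vspace{0.2cm}
iii) $H^0_v(b)\ge c|b|$ for all $b$ and $a\le|v|\le2$.

\vspace{0.2cm}
iv) $H^0_v(b)-\nabla H^0_v(e)\cdot b\ge c|b|\,|\hat b-e|^2$ for all $b\neq0$ and $(e,v)\in\supp F$.
\end{prop}

\begin{proof}
{\it Step 1: a singular profile.}
Let $F_s(e,dv)$ be the uniform probability on $\{|v|=s,\ v\perp e\}$.
The particles which start at distance $r$ from $0$ are at distance $(r^2+s^2t^2)^{1/2}$ at time $t$.
With $u:=t^2/|x|^2$, their density is therefore $(1-s^2u)_+^{d/2-1}$, and their current is
$$
j=\frac{s^2t\,x}{|x|^2}(1-s^2u)_+^{d/2-1}=-\frac1d\,\partial_t\big[x(1-s^2u)_+^{d/2}\big].
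$$
For free particles, $\dv\Pi^0=-\partial_tj$.
So the choice $F=d\,(F_1+0.9^d F_{1/\sqrt d})$ gives
$$
E^0=\partial_t^2[xG(u)],\qquad G(u):=(1-u)_+^{d/2}+0.9^d\,(1-u/d)_+^{d/2},
$$
$$
x\cdot E^0=d(1-u)_+^{d/2-2}\big((d-1)u-1\big)+0.9^d\,(1-u/d)_+^{d/2-2}\big((1-\tfrac1d)u-1\big).
$$
The last expression is negative at $u=0$, and it vanishes at $u=4d$.
For large $d$ it is negative at $u=\frac14$, because $\sqrt3/2<0.9$.
Thus i) and ii) hold with $a=1/(2\sqrt d)$ and a small $\kappa>0$.

\vspace{0.2cm}
{\it Step 2: its line integrals.}
Let $\Psi(t,x):=\int_0^{|x|}rG(t^2/r^2)\,dr$, so that $p^0=-\partial_t^2\Psi$ for $t>0$.
With $L:=\partial_t+v\cdot\nabla$ we have $\partial_t^2=L(L-2v\cdot\nabla)+(v\cdot\nabla)^2$.
The first term contributes nothing to $H^0_v$.
Indeed, $L$ is the derivative along the lines of integration, and the second difference of $(\partial_t-v\cdot\nabla)\Psi$ at the points $tv\pm b$, $tv$ tends to zero as $t\to0$ and is $O(1/t)$ as $t\to\infty$.
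Hence
$$
H^0_v(b)=\int_0^\infty\big[W(t,tv+b)+W(t,tv-b)-2W(t,tv)\big]dt,
$$
where $W:=|v|^2G(u)-2uG'(u)(v\cdot\hat x)^2$.

We estimate $H_v^0/|v|^2$ in $C^2(\{\frac12\le|b|\le2\})$, uniformly in $0<|v|\le2$, using operator norms for derivatives.
The second summand of $G$ contributes $O(0.9^d)$, since the derivatives of $(1-u/d)_+^{d/2}$ up to order three are $O(e^{-u/4})$.
For the first summand, we have $u\ge\frac14$ at $(t,tv)$, and $u\ge18^{-2}$ on the segment joining $tv\pm b$ if $t\ge\frac18$.
So the range $t\ge\frac18$ and the term $W(t,tv)$ give contributions which are exponentially small in $d$.
For $t\le\frac18$ we have $|tv\pm b|\ge\frac14$, and we substitute $t=s/\sqrt d$.
By dominated convergence, as $d\to\infty$,
\begin{align*}
\frac{\sqrt d}{|v|^2}H^0_v(b)&=2\int_0^\infty\Big(1+\frac{s^2}{|b|^2}(\hat v\cdot\hat b)^2\Big)e^{-s^2/2|b|^2}ds+o(1)\\
&=\sqrt{2\pi}\Big(|b|+\frac{(\hat v\cdot b)^2}{|b|}\Big)+o(1)
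\end{align*}
in the above norm. This proves iii).
At a unit vector $e\perp v$ the last parenthesis has gradient $e$, and $|b|-e\cdot b=\frac12|b||\hat b-e|^2$.
Moreover, Taylor's formula gives, for every $1$-homogeneous function $g$,
\begin{equation}\label{open}
|g(b)-\nabla g(e)\cdot b|\le C\|g\|_{C^2}|b|\,|\hat b-e|^2,
\end{equation}
with an absolute constant $C$. So iv) holds for large $d$.

\vspace{0.2cm}
{\it Step 3: smoothing.}
Fix $d$.
By (\ref{gradH}) and (\ref{open}), the four properties survive a small enlargement of $\supp F$, and a small uniform change of $E^0$ and $DE^0$ on the unit sphere of $\R^{1+d}$.
Averaging first over nearby speeds $s$, we obtain a profile $\phi(|v|)\delta_0(e\cdot\hat v)$ with $\phi$ smooth.
We now replace $\delta_0$ by an even mollifier $\psi$.
For $(t,x)$ on the unit sphere, split the integral defining $\Pi^0$ smoothly into pieces where $|y|$ is comparable to a dyadic number $\rho\le C$.
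On such a piece, $k:=\hat y\cdot\hat v$ has derivatives of order $m$ bounded by $C\rho^{-m}$, and
$$
\nabla_vk=\frac{\hat y-k\hat v}{|v|}-t\,\frac{\hat v-k\hat y}{|y|}
$$
has length comparable to $1/\rho$ where $k$ is small.
By the coarea formula the piece equals $\int\psi(k)g_\rho(t,x,k)\,dk$, with $|\partial_kD_x^mg_\rho|\le C\rho^{d-m}$.
These bounds are summable for $m\le2$, so $E^0$ and $DE^0$ converge uniformly on the sphere as $\psi\to\delta_0$.
\end{proof}

From now on $d$, $F$, $a$ and $\kappa$ are fixed, and $c,C$ denote positive constants which may change from line to line.

\begin{coro}\label{breg}
Let $\alpha>0$ be small, $(\hat y,v)\in\supp F$, and $\max(|y|,|y'|)=1$. Then
$$
H^\alpha_v(y')-H^\alpha_v(y)-\nabla H^\alpha_v(y)\cdot(y'-y)\ge c\,(\alpha+1-|y|^\alpha)\,|y'-y|^2 .
$$
\end{coro}

\begin{proof}
The $1$-homogeneous function $(H_v^\alpha)^{1/(1+\alpha)}$ is $C^2$-close to $H_v^0$ on the sphere, so it also satisfies iii) and iv).
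Let $n,n'$ be its values at $y,y'$.
By iv), the left side is at least
$$
(1+\alpha)\int_n^{n'}(s^\alpha-n^\alpha)\,ds+c\,nn'|\hat y'-\hat y|^2\ \ge\ c\alpha\,|n'\hat y'-n\hat y|^2\ \ge\ c\alpha|y'-y|^2 .
$$
This suffices if $|y|$ is bounded from below.
If $|y|$ is small, then $|y'|=1$ and $n\le n'/2$.
In this case the integral is also at least $\frac{n'}2((\frac{n'}2)^\alpha-n^\alpha)\ge c(1-|y|^\alpha)-C\alpha$, and we combine the two bounds.
\end{proof}

\section{Construction of the flow}

\noindent
{\bf Notations.}
Let $\delta>0$ be small; it is chosen last, and the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on it.
For $0<\lambda\le1$ we set
$$
\alpha(\lambda):=\frac1{\delta^{-2}+\log(1/\lambda)},\quad
\ep:=\delta\alpha,\quad
\sigma:=(\delta^2/\alpha)^{\kappa\delta},\quad
\ell(\lambda):=\lambda\sigma(\lambda).
$$
On the time scale $\lambda$, the cloud will have density $\ep$, speed $\sigma$ and size $\ell$.
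We have $\alpha\le\delta^2$, $\lambda\ep'=\alpha\ep$ and $\lambda\sigma'=-\kappa\ep\sigma$.
So $\ell$, $\ep\sigma$ and $\ep\sigma^2$ are increasing, and for $\mu\le\lambda$
\begin{equation}\label{slow}
1\le\frac{\sigma(\mu)}{\sigma(\lambda)}\le\frac{\ep(\lambda)}{\ep(\mu)}=1+\alpha(\lambda)\log\frac\lambda\mu\le\Big(\frac\lambda\mu\Big)^{\delta^2}.
\end{equation}
Let $\tau(x):=\ell^{-1}(|x|\wedge1)$ and $\varrho(t,x):=\max(|t|,\tau(x))$.

To work {\it at scale} $\lambda$ means to take $\lambda$ and $\ell(\lambda)$ as units of time and length.
A force $E$ and a phase space density $f$ then become
$$
E_\lambda(t,x):=\frac{\lambda}{\sigma}E(\lambda t,\ell x),\qquad f_\lambda(t,x,v):=\sigma^df(\lambda t,\ell x,\sigma v).
$$
Let $\Sigma:=\{\frac12\le\max(|t|,|x|)\le4\}$.
We denote by $\|\cdot\|_m$ the supremum over the admissible times of the H\"older norms $C^m_x$ on the time slices of $\Sigma$.
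Finally, $M^\lambda$ is the force which equals $\ep(\lambda)E^{\alpha(\lambda)}$ at scale $\lambda$.

\begin{lem}\label{drift}
With $Q:=\max(\lambda/\mu,\mu/\lambda)$ we have $\|(M^\lambda-M^\mu)_\mu\|_1\lesssim\ep(\mu)^2Q^{1/8}$.
\end{lem}

\begin{proof}
Let $u:=\alpha(\mu)\log(\mu/\lambda)$ and $S:=(1+u)^{\kappa\delta}$. By homogeneity,
$$
(M^\lambda)_\mu(t,x)=\ep(\mu)\,\frac{e^{u/(1+u)}}{1+u}\,S\,E^{\alpha(\mu)/(1+u)}(t,x/S).
$$
If $|u|\le\frac12$, the error is $\lesssim\ep(\mu)(u^2+\delta|u|)\lesssim\ep(\mu)^2(1+\log^2Q)$.
Otherwise $Q\ge e^{1/(2\alpha(\mu))}$, so $\ep(\mu)Q^{1/16}\ge1$, while both fields are $O(\ep(\mu)Q^{1/16})$ by (\ref{slow}).
\end{proof}

\noindent
{\bf The fixed point problem.}
Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$.
At time $0$ we prescribe
$$
f^0(y,v):=\chi(|y|)\,\ep(\tau)\,\sigma(\tau)^{-d}F\big(\hat y,v/\sigma(\tau)\big),\qquad\tau=\tau(y),\ y\ne0 .
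$$
We use constants $T\ll\lambda_0\ll1\ll K\ll K'$, all independent of $\delta$, and we assume that $K'\ep\le\delta$.
Let $\mathcal K$ be the convex set of continuous vector fields $E$ on $([-T,T]\times\R^d)\setminus\{(0,0)\}$ which are radial, even in $t$, zero for $|x|\ge1$, and satisfy
\begin{align}
\|E_\lambda\|_{7/2}&\le K\ep(\lambda),&&0<\lambda\le1,\label{K1}\\
\|E_\lambda-\ep(\lambda)E^{\alpha(\lambda)}\|_1&\le K'\ep(\lambda)^2,&&0<\lambda\le\lambda_0.\label{K2}
\end{align}
This set is not empty: by Lemma \ref{drift} it contains $\sum_{n\ge0}(\chi_n-\chi_{n+1})M^{2^{-n}}$, where $\chi_n:=\chi(2^n|t|)\chi(|x|/\ell(2^{-n}))$.
For $E\in\mathcal K$,
\begin{equation}\label{size}
|E|\le K\frac{\ep(\varrho)\sigma(\varrho)}{\varrho},\qquad|DE|\le K\frac{\ep(\varrho)}{\varrho^2}.
\end{equation}
The right sides decrease in $\varrho$, so $\varrho$ may be replaced by $|t|$.
We call {\it particle} a solution of $\ddot X=E(t,X)$ with $X(0)\neq0$ and $(X(0),\dot X(0))\in\supp f^0$.
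In the next two lemmas the constants do not depend on $K,K'$.

\begin{lem}\label{conf}
Let $E\in\mathcal K$, let $X$ be a particle, $\tau:=\tau(X(0))$, and $\lambda:=\max(\tau,|t|)$ with $|t|\le T$. Then
$$
a\,\sigma(\lambda)\le|\dot X(t)|\le2\sigma(\lambda),\qquad\varrho(t,X(t))\asymp\lambda,\qquad|X(t)|<\tfrac34 .
$$
\end{lem}

\begin{proof}
By symmetry let $t\ge0$, and fix a large $\Lambda$.
At scale $\tau$ and up to time $\Lambda$, the particle and its velocity are within $O_\Lambda(\delta)$ of the free motion, by (\ref{size}).
This gives the bounds on the speed for $t\le\Lambda\tau$.
Afterwards, put $w:=X/\ell(t)$ and $m:=\dot X/\sigma(t)$.
With $\ep=\ep(t)$, and $E_t$ the force at scale $t$,
\begin{equation}\label{ode}
t\dot m=E_t(1,w)+\kappa\ep m,\qquad t\frac d{dt}(m-w)=E_t(1,w)-(1-\kappa\ep)(m-w).
\end{equation}
The second equation gives $|m-w|\lesssim\Lambda^{-1}+\delta$.
As long as $|m|\le2$, the first one and (\ref{K2}) then give
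$$
t\,m\cdot\dot m=\ep\big[m\cdot E^0(1,m)+\kappa|m|^2+O(\Lambda^{-1}+\delta)\big].
$$
By Proposition \ref{model}, ii), $|m|$ cannot leave $[a,2]$ if $\Lambda$ is large and $\delta$ is small.
Integrating, $|X(t)-X(0)|\lesssim\ell(t)\le\sqrt t$, and $|X(t)|\ge\frac12|X(0)|$ for $t\le\tau/4$.
The other assertions follow, since $T$ is small.
\end{proof}

Let $f(t,x,v)$ be the density obtained by transporting $f^0$ along the particles, and let
$$
\theta:=\int f\,dv,\qquad j:=\int vf\,dv,\qquad\Pi:=\int v\otimes v\,f\,dv .
$$
The next lemma says that these moments have one more derivative than $E$.

\begin{lem}\label{mom}
Let $E\in\mathcal K$, let $q(v)$ be a monomial of degree at most $3$, and write $\ep=\ep(\lambda)$, $\alpha=\alpha(\lambda)$.
If $d$ is large, then $\|\int qf_\lambda\,dv\|_{9/2}\lesssim\ep$ for $\lambda\le1$, and for $\lambda\le\lambda_0$
$$
\Big\|\int q\,\big[f_\lambda-\ep|y|^\alpha F(\hat y,v)\big]dv\Big\|_2\lesssim K\ep^2\qquad(y=x-tv).
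$$
\end{lem}

\begin{proof}
We work at scale $\lambda$, with $t\ge0$.
Split $f^0$ smoothly into pieces where $|y|\asymp\rho$, with $\rho$ dyadic, and let $g$ be the evolution of one piece.
By Lemma \ref{conf}, only the pieces with $\rho\lesssim1$ reach $\Sigma$, and there their speeds are bounded.
If $\lambda\le\lambda_0$, the cutoff $\chi$ equals $1$ on them.
The letter $N$ stands for exponents which {\it do not depend on $d$}.
We prove both estimates for $g$ with an additional factor $\rho^{d/2-N}$, which is summable for large $d$.

\vspace{0.2cm}
{\it Step 1: the flow.}
The piece has a time scale $h\asymp\tau/\lambda$ with $\rho^2\lesssim h\lesssim\rho$.
By Lemma \ref{conf} and (\ref{K1}), near its particles the force is $O(K\ep\rho^{-N})$ in $C^{7/2}$, and $|DE|\le\frac3{16}(s+h)^{-2}$ at time $s$.
For a solution of $\ddot\xi=DE\,\xi$, the logarithmic derivative of $|\xi|/(s+h)+|\dot\xi|$ is thus at most $2/(s+h)$ in absolute value.
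Together with Duhamel's formula for the higher derivatives, this shows that the flow maps, in both directions of time, are $O(\rho^{-N})$ in $C^{7/2}$ near the piece.
The initial datum $g^0$ is $O(\ep\rho^{-N})$ in $C^5$.

If $|\ddot\xi|\le\frac3{16}(s+h)^{-2}|\xi|$ and $\xi(t)=0$, then $|\xi|''\ge-\frac3{16}(s+h)^{-2}|\xi|$ where $\xi\neq0$.
The corresponding equation has the solutions $(s+h)^{1/4}$ and $(s+h)^{3/4}$, and Sturm's comparison gives
\begin{equation}\label{sturm}
|\xi(s)|\ge\Big(\frac{s+h}{t+h}\Big)^{1/4}(t-s)\,|\dot\xi(t)|,\qquad0<s<t .
\end{equation}

\vspace{0.2cm}
{\it Step 2: the support.}
For $(t,x)\in\Sigma$, the support $V$ of $g(t,x,\cdot)$ has measure $O(\rho^{d/2})$.
This is clear if $\rho\asymp1$.
If $\rho$ is small and $V\neq\emptyset$, then $t\asymp1$.
Let $\xi$ be the difference of two particles of the piece which meet at $(t,x)$.
Their speeds at time $s$ are $O(s^{-1/4})$, so $|\xi(\rho)|\lesssim\rho^{3/4}$.
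By (\ref{size}), inequality (\ref{sturm}) applies with $h=0$, and for $s=\rho$ it gives $|\dot\xi(t)|\lesssim\rho^{1/2}$.

\vspace{0.2cm}
{\it Step 3: comparison with the model.}
Let $\tilde g$ be the free evolution of the corresponding piece of $\ep|y|^\alpha F(\hat y,v)$.
On $\Sigma$, its support in $v$ has measure $O(\rho^d)$.
As in Lemma \ref{drift}, the formulas for $\ep$ and $\sigma$ show that $g-\tilde g$ is $O(\ep^2\rho^{-N})$ in $C^2$ at time $0$.
Moreover, $(\partial_t+v\cdot\nabla_x)(g-\tilde g)=-E\cdot\nabla_vg$, which is $O(K\ep^2\rho^{-N})$ in $C^2$ by Step 1.
We integrate along free lines, and then over the two supports in $v$. This gives the second estimate.

\vspace{0.2cm}
{\it Step 4: the additional derivative.}
Steps 1 and 2 bound the derivatives of $\int qg\,dv$ up to order three.
For the fourth ones we may assume that $E$ is smooth in $x$, since for a fixed piece the above bounds persist under a small mollification.
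Let $X_s(x,v)$ be the position at time $s$ of the trajectory which has the state $(x,v)$ at time $t$.
Differentiating the flow four times and using Duhamel's formula,
$$
D_x^4g(t,x,v)=\int_0^tk_s(x,v)\cdot D^4E(s,X_s)\,ds+k'(x,v).
$$
Here $k_s$ involves only first derivatives of $g^0$ and of the flow, and $k'$ involves at most three derivatives of $E$ and of the flow.
Both vanish outside $\supp g(t)$, and they are $O(\ep\rho^{-N})$ in $C^2$ and in $C^{1/2}$, respectively.
The term $k'$ is handled by Step 2.

Put $\phi:=D^3E(s,\cdot)$ and $I_s(x):=\int q\,k_s\cdot D\phi(X_s)\,dv$.
The matrix $\partial_vX_s/(t-s)$ is minus the average of $\partial_v\dot X$ over $[s,t]$, so it is $O(\rho^{-N})$ in $C^2$.
By (\ref{sturm}), the same holds for its inverse.
We write
$$
D\phi(X_s)=\partial_v[\phi(X_s)-\phi_*]\,(\partial_vX_s)^{-1},
$$
where the constant $\phi_*$ is the value of $\phi(X_s)$ at some point of $V$.
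On $V$ we have $|X_s-x|\lesssim\rho^{-N}(t-s)$, hence $|\phi(X_s)-\phi_*|\lesssim\rho^{-N}(t-s)^{1/2}$.
We integrate by parts in $v$.
Then we differentiate the result in $x$, and integrate by parts once more in the term where the derivative falls on $\phi$.
We obtain
$$
|I_s|\lesssim\ep\rho^{d/2-N}(t-s)^{-1/2},\qquad|\nabla I_s|\lesssim\ep\rho^{d/2-N}(t-s)^{-3/2}.
$$
To estimate $\int_0^t(I_s(x)-I_s(x'))\,ds$, use the first bound for $t-s\le|x-x'|$ and the second one elsewhere.
It follows that $\int_0^tI_s\,ds$ is $O(\ep\rho^{d/2-N})$ in $C^{1/2}$.
\end{proof}

In particular $\theta\le\frac12$, and outside the origin
\begin{equation}\label{bal}
\partial_t\theta+\dv j=0,\qquad\partial_tj+\dv\Pi=\theta E .
\end{equation}

\begin{prop}\label{fixed}
There exists $E\in\mathcal K$ such that $E=\dv\big(\Pi+\frac{j\otimes j}{1-\theta}\big)$.
\end{prop}

\begin{proof}
Denote the right side by $\Phi(E)$.
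It is radial, even in $t$, and zero for $|x|\ge1$, and its formula is the same at every scale.
By Lemma \ref{mom}, it satisfies (\ref{K1}) with a constant $C$ and (\ref{K2}) with a constant $CK$.
So $\Phi(\mathcal K)\subset\mathcal K$ if $K\ge C$ and $K'\ge CK$.

The set $\mathcal K$ is closed under locally uniform convergence outside the origin.
For this topology $\Phi$ is continuous: each piece of $f$ depends continuously on $E$, the series of moments converge uniformly, and their derivatives are controlled by interpolation.
By Lemma \ref{mom}, (\ref{bal}) and the analogous equation for $\Pi$, the fields $\Phi(E)$ are locally equi-Lipschitz in $(t,x)$.
So $\Phi(\mathcal K)$ is relatively compact, and the Schauder--Tychonoff theorem applies.
\end{proof}

\section{Minimality of the trajectories}

We fix $E$ as in Proposition \ref{fixed}, and we allow the constants to depend on $K,K'$.
Let $p$ be the radial function with $\nabla p=-E$ which vanishes for $|x|\ge1$.
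Since $\lambda(\sigma^2)'=-2\kappa\ep\sigma^2$, (\ref{size}) gives $|p(t,x)|\lesssim\sigma(|t|)^2$, which is integrable in time.

By (\ref{K2}), Lemma \ref{drift} and (\ref{slow}), at any scale $\lambda$ and at the points which come from $\{\varrho\le\lambda_0\}$ we have
\begin{equation}\label{glob}
\big|D^m\big(E_\lambda-\ep(\lambda)E^{\alpha(\lambda)}\big)\big|\lesssim\ep(\lambda)^2\,r^{-1-m}\max(r,1/r)^{1/4},
\end{equation}
where $r:=\max(|t|,|x|)$ and $m=0,1$.

\begin{prop}\label{min}
For every particle $X$ and every $\zeta\in H^1_0((-T,T);\R^d)$,
$$
S_p(X+\zeta)-S_p(X)\ge\frac1{16}\int_{-T}^T|\dot\zeta|^2dt .
$$
\end{prop}

\begin{proof}
Let $y:=X(0)$, $z:=\zeta(0)$, $y':=y+z$, $\tau:=\tau(y)$ and $\lambda:=\max(\tau,\tau(y'))$.
We write $\alpha,\ep,\sigma,\ell$ for the values at $\lambda$, and $\alpha_0,\ep_0,\sigma_0$ for those at $\tau$. We also set
$$
u:=\alpha\log\frac\lambda\tau=\frac\ep{\ep_0}-1,\qquad
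\beta:=\frac{\ep_0\sigma_0}{\ep\sigma}=(1+u)^{\kappa\delta-1},\qquad v_0:=\frac{\dot X(0)}{\sigma_0}.
$$
Thus $(\hat y,v_0)\in\supp F$.
We say that $z$ is {\it short} if $|z|\le\ell/8$.
In that case $\lambda\asymp\tau$, and $\varrho\gtrsim\lambda$ on the segments joining $X(t)$ to $X(t)+z$.
With $R(t,z):=p(t,X+z)-p(t,X)+E(t,X)\cdot z$, the equation of motion gives
$$
S_p(X+\zeta)-S_p(X)=\frac12\int|\dot\zeta|^2dt-\int R(t,\zeta(t))\,dt .
$$

\vspace{0.2cm}
{\it Step 1: reduction to a translation.}
Let $g(t):=|E(t,X+z)-E(t,X)|$. By (\ref{size}),
$$
|R(t,\zeta)-R(t,z)|\le g\,|\zeta-z|+\delta\,t^{-2}|\zeta-z|^2,
$$
$$
g(t)\lesssim\ep|z|\lambda^{-2}\min\big(|t/\lambda|^{-1},|t/\lambda|^{-7/4}\big).
$$
For the second line, use the bound on $DE$ if $|t|\ge\lambda$ or $z$ is short, and the bound on $E$ otherwise.
Hence the function $t\mapsto\int_{|s|>|t|}g\,ds$ has squared $L^2$-norm $O(\ep^2|z|^2/\lambda)$.
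By Fubini's theorem and the inequalities of Young and Hardy,
$$
S_p(X+\zeta)-S_p(X)\ge\frac18\int|\dot\zeta|^2dt+I-C\frac{\ep^2|z|^2}\lambda,\qquad I:=-\int_{-T}^TR(t,z)\,dt .
$$
Now $\int|\dot\zeta|^2dt\ge2|z|^2/T$ and $\ep=\delta\alpha$. For small $\delta$, it is therefore enough to prove that
\begin{equation}\label{goal}
I\ge c\,\frac{\ep\alpha|z|^2}\lambda-C\,\frac{\delta|z|^2}T .
\end{equation}

\vspace{0.2cm}
{\it Step 2: the deflection.}
Let $Y(t):=\frac12(X(t)+X(-t))$, so that $Y(0)=y$ and $2\dot Y(t)=\int_{-t}^tE(s,X)\,ds$.
Since $E$ is even in $t$ and odd in $x$, we have $\ddot Y=A(t)Y$, where $A(t)$ is the average of $DE(t,\cdot)$ over the segment joining $-X(-t)$ to $X(t)$.
Thus $|A(t)|\lesssim\ep(t)/t^2$.
For $t\le\tau$, Lemma \ref{conf} and (\ref{size}) give $|\dot Y|\lesssim\ep_0\sigma_0$.
For $t\geq\tau$ we use $|Y(t)|\le|y|+t\sup_{[0,t]}|\dot Y|$ and $\int_\tau^t\ep(s)\frac{ds}s=\delta\log(\ep(t)/\ep_0)$.
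Gronwall's lemma yields
\begin{equation}\label{defl}
|\dot Y(t)|\lesssim\ep_0\sigma_0\,(\ep(t)/\ep_0)^{C\delta},\qquad\tau\le t\le T .
\end{equation}
In particular $|\dot Y(t)|\lesssim\ep\sigma$ for $t\le\lambda\wedge T$.

It follows that $|I|\lesssim\ep|z|^2/\lambda$.
Indeed, if $|t|\ge\lambda$ or $z$ is short, we bound $R$ by means of $DE$.
In the remaining case, $|p(t,X+z)-p(t,X)|\lesssim\ep\sigma^2(1+\log(\lambda/|t|))$ by radial integration, and the linear term of $R$ integrates to $2z\cdot\dot Y(\lambda\wedge T)$.
This proves (\ref{goal}) for $\lambda\ge T$, so from now on $\lambda<T$.

Set $\Gamma(s):=2\dot Y(s)+2\int_s^TA(t)y\,dt$.
Then $\Gamma'=2A(Y-y)$, and by (\ref{defl})
\begin{equation}\label{gam}
|\Gamma(\lambda)-\Gamma(\tau)|\lesssim\ep_0\sigma_0\,\delta\,(1+u)^{C\delta}\log(1+u)\lesssim\ep\sigma\delta\,(u\wedge1).
\end{equation}

\vspace{0.2cm}
{\it Step 3: passage to the model.}
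We now work at scale $\lambda$, so $\max(|y|,|y'|)=1$ and $|t|\le T':=T/\lambda$.
Since $T\ll\lambda_0$, (\ref{glob}) is available at all the points where $E$ is evaluated below.
Let $v:=\dot X(1)$.
By Lemma \ref{conf} and (\ref{ode}),
\begin{equation}\label{vv}
a\le|v|\le2,\qquad|v-v_0|\lesssim\ep+\delta\log(1+u).
\end{equation}
We have $|\dot X(1)-\dot X(-1)|\lesssim\ep$ by Step 2, and $|\ddot X|\lesssim\ep\max(|t|^{-1},|t|^{-3/4})$. Hence
\begin{equation}\label{line}
|X(t)-y-tv|\lesssim\ep\max(|t|^{3/4},|t|^{5/4}).
\end{equation}
Let $R^\alpha$ be defined like $R$, with $p^\alpha$ and $y+tv$ in place of $p$ and $X$.
We first replace the force, using (\ref{glob}), and then the path, using (\ref{line}) and $|D^2E^\alpha|\lesssim|t|^{\alpha-3}$.
For $1\le|t|\le T'$, respectively $1\le t\le T'$, we get
\begin{align}
R(t,z)&=\ep R^\alpha(t,z)+O(\ep^2|z|^2|t|^{-3/2}),\label{far}\\
2A(t)y&=\ep\big[E^\alpha(t,tv+y)-E^\alpha(t,tv-y)\big]+O(\ep^2t^{-3/2}).\label{farA}
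\end{align}
The integrals of the two model terms beyond $T'$ are $O(\delta|z|^2/T')$ and $O(\delta/T')$, because $\ep\,(T')^\alpha\le\ep(T)\le\delta$.

If $z$ is short, the same comparison gives $R=\ep R^\alpha+O(\ep^2|z|^2)$ for $|t|\le1$.
Also $u\lesssim\alpha$, so $|v-v_0|\lesssim\ep$. By (\ref{gradH}),
$$
I=\ep\big[H^\alpha_{v_0}(y')-H^\alpha_{v_0}(y)-\nabla H^\alpha_{v_0}(y)\cdot z\big]+O\big((\ep^2+\delta/T')|z|^2\big),
$$
and (\ref{goal}) follows from Corollary \ref{breg}.

\vspace{0.2cm}
{\it Step 4: long translations.}
Let now $\frac18<|z|\le2$.
For $|t|\le1$, radial integration of (\ref{glob}), followed by (\ref{line}), gives
$$
p(t,X+z)-p(t,X)=\ep\big[p^\alpha(t,y'+tv)-p^\alpha(t,y+tv)\big]+O(\ep^2|t|^{-1/4}).
$$
The linear term of $R$ integrates to $2z\cdot\dot Y(1)$ over this range.
Adding (\ref{far}) and using (\ref{farA}), we find
$$
I=\ep\big[H^\alpha_v(y')-H^\alpha_v(y)\big]-z\cdot\frac{\Gamma(\lambda)}\sigma+O(\ep^2+\delta/T'),
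$$
where $\Gamma$ is still expressed in the original units.
At scale $\tau$ the particle stays away from the origin of space-time.
So the comparisons of Step 3, made at that scale, together with (\ref{gradH}), give
$$
\frac{\Gamma(\tau)}{\sigma_0}=\ep_0\nabla H^{\alpha_0}_{v_0}(\hat y)+O(\ep_0^2+\delta\tau/T).
$$
In view of (\ref{gam}), we arrive at
$$
I=\ep J+O\big(\ep\delta(\alpha+u\wedge1)+\delta/T'\big),
$$
$$
J:=H^\alpha_v(y')-H^\alpha_v(y)-\beta\,\nabla H^{\alpha_0}_{v_0}(\hat y)\cdot z .
$$
It remains to show that $J\ge c(\alpha+u\wedge1)$. Note that $|y|=(\tau/\lambda)(1+u)^{\kappa\delta}$.

\vspace{0.2cm}
{\it Case 1: $u\le\delta$.}
Both $\beta$ and $|y|^\alpha$ are $1-u+O(\delta u)$, and $\alpha_0=\alpha+O(\alpha u)$.
By homogeneity, $\beta\nabla H^{\alpha_0}_{v_0}(\hat y)=\nabla H^\alpha_{v_0}(y)+O(\delta u)$.
By (\ref{vv}), replacing $v$ by $v_0$ costs $O(\delta(\alpha+u))$.
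So Corollary \ref{breg} gives $J\ge(c-C\delta)(\alpha+u)$.

\vspace{0.2cm}
{\it Case 2: $u>\delta$.}
Now $\log(\lambda/\tau)=u/\alpha>1/\delta$, so $|y|\le\delta^2$ and $|y'|=1$.
Since also $\alpha_0\le\alpha\le\delta^2$, Proposition \ref{model}, iv) gives
\begin{align*}
J&\ge H^0_v(y')-\beta\,\nabla H^0_{v_0}(\hat y)\cdot y'-C\delta^2\\
&\ge(1-\beta)H^0_v(y')-C\beta|v-v_0|-C\delta^2 .
\end{align*}
By Proposition \ref{model}, iii) and (\ref{vv}), the first term is at least $c(u\wedge1)$.
The other two terms, and $\alpha$ as well, are $O(\delta(u\wedge1))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}.]
The problem is invariant under separate dilations of space and time.
So we may take the above $T$, and assume that $D$ contains as large a ball around $0$ as we wish.

Let $\eta_1$ be the image of $f^0\,dy\,dv$ under the map which sends an initial state to its particle.
Its marginals are $\theta\,dx$.
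We fill the remaining volume with a fluid of density $n:=1-\theta$ and velocity $U:=-j/n$.
The field $U$ is radial, $C^1$ outside the origin, and zero for $|x|\ge1$.
By Lemma \ref{conf}, $|U|\lesssim\sigma(\varrho)$.
Since $(\theta,j)$ comes from a measure on paths, $\partial_tn+\dv(nU)=0$ in the sense of distributions, also across the origin.
By the superposition principle (\cite{AmGiSa08}, Theorem 8.2.1), such a solution, having finite kinetic action, is the family of marginals of a measure $\eta_2$ carried by the integral curves of $U$.
Then $\eta:=\eta_1+\eta_2$ is an incompressible flow of finite action.

\vspace{0.2cm}
i). By (\ref{bal}) and Proposition \ref{fixed},
$$
n(\partial_tU+U\cdot\nabla U)=-\partial_tj+\dv\frac{j\otimes j}n=E-\theta E=nE .
$$
So the radial potential $\varphi$ of $U$ which vanishes for $|x|\ge1$ satisfies $\partial_t\varphi+\frac12|U|^2+p=0$ for $t\ne0$.
It is continuous everywhere, by the bound on $U$.
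Hence, for every path of finite energy,
$$
S_p(\omega)=\varphi(T,\omega(T))-\varphi(-T,\omega(-T))+\frac12\int|\dot\omega-U(t,\omega)|^2dt .
$$
Now $\eta_2$-a.e. path has $\omega(0)\ne0$, so it is the only integral curve of $U$ with its starting point.
Therefore it is the only minimizer of $S_p$ with its endpoints.
For the particles, the same holds by Proposition \ref{min}.
On the torus we also note that a competitor which leaves the large ball has a larger value of $S_p$ than any particle, because $\sup_x|p(t,x)|$ is integrable and the particles have bounded action.
By Lemma \ref{crit}, assertion i) holds and $p$ is a pressure for $\eta$.

\vspace{0.2cm}
ii). At time $t$, all speeds are $O(\sigma(|t|))$.
By Lemma \ref{conf}, the particles with $\tau\le|t|$, which have positive mass, have speed at least $a\sigma(|t|)$.
So ii) holds with $\gamma:=\kappa\delta$.

\vspace{0.2cm}
iii). The regularity of $p$ follows from the definition of $\mathcal K$.
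By (\ref{K2}) at scale $\tau=\tau(x)$ and Proposition \ref{model}, i), for small $x$
$$
x\cdot\nabla p(0,x)\asymp\ep(\tau)\sigma(\tau)^2=-\frac{\tau}{2\kappa}(\sigma^2)'(\tau).
$$
Since $d\log|x|/d\log\tau\in[\frac12,1]$, integration gives $-p(0,x)\asymp\sigma(\tau(x))^2$ as $x\to0$.
\end{proof}

\subsection{Final remarks}

a) The logarithmic rate comes from two competing requirements.
The speed changes at the relative rate $\kappa\ep$ per scale, so it can blow up only if $\int_0\ep(\lambda)\frac{d\lambda}\lambda=\infty$.
On the other hand, $H^0_v$ is linear along rays.
In that direction the convexity in Proposition \ref{min} is due to the decay of the density alone, and it is of size $\lambda\ep'$, while the nonlinear errors are of size $\ep^2$.
Our choice satisfies $\ep^2=\delta\lambda\ep'$.
The resulting pressure lies in $L^q$ for every finite $q$.

b) The large dimension is used in Proposition \ref{model}, and for summing over the scales in Lemma \ref{mom}.
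We have not computed $d_0$, and we do not know whether Theorem \ref{main} holds for $d=2$ or $d=3$.

\begin{thebibliography}{99}

\bibitem{AmFi08} L. Ambrosio, A. Figalli, On the regularity of the pressure field of Brenier's weak solutions to incompressible Euler equations, {\it Calc. Var. Partial Differential Equations} {\bf 31} (2008), 497--509.

\bibitem{AmFi09} L. Ambrosio, A. Figalli, Geodesics in the space of measure-preserving maps and plans, {\it Arch. Ration. Mech. Anal.} {\bf 194} (2009), 421--462.

\bibitem{AmGiSa08} L. Ambrosio, N. Gigli, G. Savar\'e, {\it Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{Ar66} V. Arnold, Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits, {\it Ann. Inst. Fourier} {\bf 16} (1966), 319--361.

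\bibitem{BeFiSa09} M. Bernot, A. Figalli, F. Santambrogio, Generalized solutions for the Euler equations in one and two dimensions, {\it J. Math. Pures Appl.} {\bf 91} (2009), 137--155.

\bibitem{Br89} Y. Brenier, The least action principle and the related concept of generalized flows for incompressible perfect fluids, {\it J. Amer. Math. Soc.} {\bf 2} (1989), 225--255.

\bibitem{Br93} Y. Brenier, The dual least action problem for an ideal, incompressible fluid, {\it Arch. Ration. Mech. Anal.} {\bf 122} (1993), 323--351.

\bibitem{Br99} Y. Brenier, Minimal geodesics on groups of volume-preserving maps and generalized solutions of the Euler equations, {\it Comm. Pure Appl. Math.} {\bf 52} (1999), 411--452.

\bibitem{Br13} Y. Brenier, Remarks on the minimizing geodesic problem in inviscid incompressible fluid mechanics, {\it Calc. Var. Partial Differential Equations} {\bf 47} (2013), 55--64.

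\bibitem{HaRo16} D. Han-Kwan, F. Rousset, Quasineutral limit for Vlasov--Poisson with Penrose stable data, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 49} (2016), 1445--1495.

\bibitem{LaSa19} H. Lavenant, F. Santambrogio, New estimates on the regularity of the pressure in density-constrained mean field games, {\it J. Lond. Math. Soc.} {\bf 100} (2019), 644--667.

\end{thebibliography}

\end{document}
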